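# The classification of Riemannian geometries with parallel skew torsion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify metric connections with parallel skew-symmetric torsion, in every dimension and with no assumption on the holonomy. Apart from factors with irreducible holonomy, a complete simply connected example is a quotient $(\Sigma_1\times\dots\times\Sigma_r\times G/K)/S$. Here each $\Sigma_i$ is Sasakian or 3-$(\alpha,\delta)$-Sasakian, $G/K$ is naturally reductive, and $S$ is a product of copies of $\mathbb R$, $\mathbb R^3$ and $SU(2)$. This presentation is unique, and we list the algebraic data that occur. We deduce the holonomy algebra and the parallel spinors. In dimension eight this completes and corrects Puhle's description of Spin(7)-manifolds with parallel torsion.

## 1. Introduction and results

A *geometry* is a connected Riemannian manifold $(M,g)$ with a 3-form $T$ that is parallel for $\nabla=\nabla^g+\frac12T$. Examples are naturally reductive spaces and Sasakian, nearly Kähler and nearly parallel $G_2$-manifolds. For $T=0$, the theorems of de Rham and Berger reduce all geometries to a short list of building blocks. For $T\neq0$ the de Rham theorem fails, and the problem is to find what replaces it.

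### Previous results

* Cleyton and Swann [CS], completed by Moroianu and Schwahn [MS1], settled irreducible holonomy. If the holonomy algebra is irreducible, $T\ne0$ and $\nabla R\neq0$, then $M$ is 3-dimensional, strictly nearly Kähler of dimension 6, or nearly parallel $G_2$.
* Storm [S1] described all naturally reductive spaces, which is the case $\nabla R=0$. They are listed up to dimension 8 in [AFF, S2].
* Cleyton, Moroianu and Semmelmann [CMS] showed that every geometry fibres locally, with naturally reductive fibres, and encoded it in a principal bundle with parallel curvature. They obtained a local classification when the holonomy acts trivially on the vertical distribution.
* Other classifications assume more: a nearly Kähler structure [N], a torsion stabilizer acting almost irreducibly [MS1], closed torsion [BPT, MS2], holonomy in $G_2$ [F, MSe], or a Spin(7)-structure whose torsion has non-abelian isotropy [P].

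For general reducible holonomy only partial results have been available; see the introduction of [Ch]. We solve the general problem, locally and globally. As with de Rham and Berger, the answer is in terms of building blocks: we do not classify Kähler or quaternion-Kähler metrics themselves.

### Conventions

We identify $\mathfrak{so}(V)$ with $\Lambda^2V$ and write $T_Z=T(Z,\cdot)$. For a 1-form $\alpha$ with values in a Lie algebra, $[\alpha,\alpha](Z,Z')=[\alpha Z,\alpha Z']$. The curvature $R$ of $\nabla$ is pair symmetric, and
$$\mathfrak S\,R(X,Y)Z=\mathfrak S\,T(T(X,Y),Z),\tag{1}$$
where $\mathfrak S$ is the cyclic sum. Suppose $TM$ is an orthogonal sum of two $\nabla$-parallel subbundles and $T$ has no mixed components. Then the geometry is locally a product [CMS, Lemma 3.2], and globally so if $M$ is complete and simply connected. We say that the subbundles *split off*.

Let $\theta$ be the projection of a tangent bundle onto a Euclidean subbundle $\mathcal H$, and let $D$ be a metric connection on $\mathcal H$ with $d^D\theta=0$. Then $\ker\theta$ is a Riemannian foliation, and $D$ is the pullback of the Levi-Civita connection of the local leaf spaces $N$. We call $D$ the *transverse connection* and denote its curvature by $R^N$.

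### Blocks

Let $\mathfrak c$ be $\operatorname{Im}\mathbb C$ or $\operatorname{Im}\mathbb H$, with the commutator and the standard inner product. For $\nu\in\mathbb R$, let $\mathfrak s$ be $\mathfrak c$ with the bracket $\nu[\cdot,\cdot]$. Its simply connected group is $\mathbb R$, $\mathbb R^3$ or $SU(2)$.

A *block* of type $(\mathfrak c,\nu)$ is a connected manifold $\Sigma$ with

* a pointwise injective homomorphism $\xi$ from $\mathfrak s$ to vector fields;
* an invariant complement $\mathcal H\ne0$ to $\xi(\mathfrak s)$, with an invariant metric $h$;
* skew endomorphisms $J_c$, $c\in\mathfrak c$, making $\mathcal H$ a bundle of $\mathbb C$- or $\mathbb H$-modules.

Define $\mathfrak c$-valued forms by $\eta(\xi(c))=c$, $\eta|_{\mathcal H}=0$ and $\langle\mu(X,Y),c\rangle=h(J_cX,Y)$, with $\mu$ extended by zero. We require
$$d\eta+\nu[\eta,\eta]=-\mu,\qquad DJ_c=\nu J_{[\eta,c]}.\tag{2}$$

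Up to constant rescalings, complex blocks are the Sasakian manifolds and quaternionic blocks are the 3-$(\alpha,\delta)$-Sasakian manifolds of [AD]. Locally they are the standard principal bundles over Kähler manifolds, and over hyperkähler ($\nu=0$) or quaternion-Kähler ($\nu\ne0$) manifolds. No regularity of the foliation is assumed.

A block is *complete* if $h+|\eta|^2$ is complete. It is *essential* if $D$ has irreducible holonomy and $DR^N\ne0$. For complex blocks $\nu$ plays no role in (2). For essential complex blocks we normalize it as follows, with $n=\dim_{\mathbb C}N$:
$$\nu=\varepsilon/n\ \text{ if }\operatorname{Ric}^N=\varepsilon h\text{ for a constant }\varepsilon,\qquad \nu=0\ \text{ otherwise.}\tag{3}$$

### Data

A *datum* of type $(\mathfrak c_i,\nu_i)_{1\le i\le r}$, $r\geq0$, consists of a real Lie algebra $\mathfrak g$ with a nondegenerate invariant symmetric form $Q$, a subalgebra $\mathfrak k$, and homomorphisms $\lambda_i:\mathfrak g\to\mathfrak c_i$. Let $\rho_i:\mathfrak c_i\to\mathfrak g$ be the adjoint of $\lambda_i$. We require:

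* **(D1)** $\lambda_i\rho_i=\nu_i\operatorname{id}$, and $\lambda_i\rho_j=0$ for $i\neq j$.
* **(D2)** $Q$ is positive definite on $\mathfrak m=\mathfrak k^\perp$.
* **(D3)** Each $\lambda_i(\mathfrak m)$ generates $\mathfrak c_i$, and $(\operatorname{ad},\lambda_1,\dots,\lambda_r):\mathfrak k\to\mathfrak{so}(\mathfrak m)\oplus\bigoplus\mathfrak c_i$ is injective.

Invariance of $Q$ gives $[Z,\rho_ic]=\rho_i[\lambda_iZ,c]$. Hence the $\rho_i(\mathfrak c_i)$ are mutually commuting ideals, and $\rho=\sum\rho_i:\bigoplus\mathfrak s_i\to\mathfrak g$ is a homomorphism.

### Models

A *collection* is a datum together with blocks $\Sigma_i$ of types $(\mathfrak c_i,\nu_i)$. Isomorphisms of collections may permute the indices, and may apply an automorphism of $\mathbb C$ or $\mathbb H$ simultaneously to $\lambda_i$ and to the structure of $\Sigma_i$.

Let $G$ and $S$ be the simply connected groups of $\mathfrak g$ and $\bigoplus\mathfrak s_i$, and let $K\subset G$ be the connected subgroup with Lie algebra $\mathfrak k$. Put $F=G/K$, $\Sigma=\prod\Sigma_i$ and $\mathcal H=\bigoplus\mathcal H_i$. The *model* of the collection is
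$$\mathcal M=(\Sigma\times F)/S,\qquad(\sigma,f)s=(\sigma s,\rho(s)^{-1}f).$$
The bundle $\mathcal H\oplus TF$ is a complement to the orbits. Write its elements at $(\sigma,aK)$ as $X+aU$ with $U\in\mathfrak m$. The metric is $\sum h_i(X,X)+Q(U,U)$, and the nonzero components of the 3-form are
$$T(aU,aU',aU'')=-Q([U,U'],U''),\qquad T(aU,X,Y)=-\sum_iQ\big(\operatorname{Ad}_aU,\rho_i\mu_i(X,Y)\big).\tag{4}$$
Both are $S$-invariant. With local quotients, this makes sense for every collection.

The collection is *regular* if its blocks are complete and simply connected, $K$ is closed, and $S$ modulo the kernel of its action acts freely and properly on $\Sigma\times F$. Then $\mathcal M$ is a global manifold.

**Theorem A (classification).**

1. *Every model is a geometry. The model of a regular collection is complete and simply connected.*
2. *Every complete simply connected geometry is isomorphic to $M_1\times\dots\times M_s\times\mathcal M$, where $\mathcal M$ is the model of a regular collection with essential blocks. Each $M_j$ has irreducible holonomy and $\nabla R\neq0$. It is torsion-free, or a 3-manifold with $T$ a constant multiple of the volume form, or strictly nearly Kähler of dimension 6, or nearly parallel $G_2$.*
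3. *The $M_j$ are unique up to order, and the collection is unique up to isomorphism.*
4. *Near each point, any geometry is isomorphic to a product of such irreducible factors and a local model.*

The equations (D1) can be solved completely. Let $\mathfrak l$ be a compact Lie algebra, $E$ a Euclidean $\mathfrak l$-module, and $\beta$ any invariant symmetric form on $\mathfrak l$. The *double extension* [MR] is $\mathfrak d=\mathfrak l\ltimes(E\oplus\mathfrak l^*)$, where $\mathfrak l^*$ is central in $E\oplus\mathfrak l^*$ and $[e,e']\in\mathfrak l^*$ is the functional $l\mapsto\langle le,e'\rangle$. Its quadratic form at $l+e+\varphi$ is $\beta(l,l)+|e|^2+2\varphi(l)$.

**Theorem B (list of data).** *The data are exactly the following. The algebra is an orthogonal sum of ideals*
$$\mathfrak g=\bigoplus_{\nu_i\ne0}\mathfrak c_i\ \oplus\ \mathfrak r\ \oplus\ \mathfrak d,$$
*where $Q=\nu_i^{-1}\langle\cdot,\cdot\rangle$ on $\mathfrak c_i$, $\mathfrak r$ is reductive with any nondegenerate invariant form, and $\mathfrak d$ is a double extension. If $\nu_i\ne0$, then $\lambda_i$ is the projection to $\mathfrak c_i$. If $\nu_i=0$, then $\lambda_i$ is the projection to $\mathfrak l$ followed by a homomorphism $\mathfrak l\to\mathfrak c_i$. Finally, $\mathfrak k$ is any subalgebra satisfying the open conditions (D2) and (D3).*

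For $r=0$ the models are the naturally reductive spaces, and Theorem B is a form of Storm's theorem. The datum $\mathfrak g=\operatorname{Im}\mathbb H$, $\mathfrak k=\mathbb Ri$ gives twistor spaces. The datum $\mathfrak g=(\operatorname{Im}\mathbb H)^r$, $r\ge2$, with $Q>0$ and diagonal $\mathfrak k$ gives diagonal quotients of products of 3-Sasakian manifolds.

To an essential block we attach an algebra $\mathfrak b\subset\mathfrak{so}(\mathcal H_\sigma)$ and a $\mathfrak c$-module $W$:

| Block | $\mathfrak b$ | $W$ |
|---|---|---|
| complex, $N^{2n}$ not Einstein in the sense of (3) | $\mathfrak u(n)$ | $0$ |
| complex, $N^{2n}$ Einstein, not hyperkähler | $\mathfrak{su}(n)$, $n\ge2$ | $\mathbb C^2$, where $i\in\mathfrak c$ has eigenvalues $\pm in/2$ |
| complex with $N^{4n}$ hyperkähler, or quaternionic over $N^{4n}$ | $\mathfrak{sp}(n)$ | $\operatorname{Sym}^n\mathbb C^2$, via $\mathfrak c\subset\mathfrak{sp}(1)$ |

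**Theorem C (holonomy and spinors).** *The model of a regular collection with essential blocks has holonomy algebra*
$$\mathfrak k+(\mathfrak b_1\oplus\dots\oplus\mathfrak b_r),$$
*where $\mathfrak k$ acts on $\mathfrak m$ by $\operatorname{ad}$ and on $\mathcal H_i$ through $\lambda_i$. If the model is spin, its space of $\nabla$-parallel spinors is*
$$(\Delta_{\mathfrak m}\otimes W_1\otimes\dots\otimes W_r)^{\mathfrak k},$$
*where $\Delta_{\mathfrak m}$ is the complex spinor module of $\mathfrak m$.*

For the last result, take two complex blocks, regard $\eta_i$ and $\omega_i=\mu_i$ as real forms, and let $v_1,v_2$ be a basis of a Euclidean plane. On $\Sigma_1\times\Sigma_2$ put
$$\gamma=\eta_1v_1+\eta_2v_2,\qquad g=h_1+h_2+|\gamma|^2,\qquad T=-\sum_i\langle v_i,\gamma\rangle\wedge\omega_i.\tag{5}$$
These are the geometries of Calabi–Eckmann type; compare [Be].

**Theorem D (Spin(7)).** *Let $M^8$ be a complete simply connected Spin(7)-manifold whose characteristic torsion is parallel and nonzero. Then $M$ is a product of lower-dimensional geometries, or naturally reductive, or of the form (5) with $\dim\Sigma_1=5$, $\dim\Sigma_2=3$ and*
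$$\operatorname{Ric}^{N_i}=\langle v_i,2v_1+v_2\rangle\,h_i\qquad(i=1,2).\tag{6}$$
*Conversely, in these dimensions (5) and (6) give holonomy algebra contained in $\mathfrak{spin}(7)$. This family contains compact manifolds that are neither Riemannian products nor homogeneous.*

The factors in the first case have parallel spinors, so after multiplication by a Euclidean space they fall under the $G_2$ classification [MSe]. The spaces in the second case appear in [S2]. Theorem D removes the isotropy hypothesis of [P]. It also adds a family to the dichotomy "product or naturally reductive" stated in the arXiv version of [P]: the splitting argument in §6.5 there requires $v_1\perp v_2$.

**Method.** Differences of values of $R$ are algebraic curvature tensors, a fact exploited in [CS, CMS]. We decompose $TM$ under the ideal spanned by the values of these differences, rather than under the whole holonomy algebra. What remains of $R$ is a parallel tensor. The constructions of Nomizu and Kostant [K2] apply to this tensor, although $M$ is not homogeneous, and they produce the datum. We then use the connection form introduced in [CMS], and integrate by commuting flows, so that no global leaf space is needed.

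## 2. Models are geometries

We prove Theorem A(1). Let $P=(\Sigma\times G)/S$, which is locally $\prod N_i\times G$, and let $\pi:P\to\mathcal M$ be the quotient by $K$. The form
$$\gamma=\operatorname{Ad}_{a^{-1}}\sum\rho_i\eta_i+a^{-1}da$$
descends to $P$. Identify $\ker\gamma$ with $\mathcal H$, the pullback of $\bigoplus TN_i$, and let $\theta:TP\to\mathcal H$ be the projection.

The group $G$ acts on $\mathfrak c_i$ by integrating $\operatorname{ad}\circ\lambda_i$. At $[\sigma,a]\in P$ we write $J_c$ for $J_{a\cdot c}$, and accordingly $\mu_i$ for $a^{-1}\cdot\mu_i$. Then (2) and (D1) give
$$d\gamma+[\gamma,\gamma]=-\sum\rho_i\mu_i,\qquad DJ_c=J_{[\lambda_i\gamma,c]}\quad(c\in\mathfrak c_i).\tag{7}$$

The pair $(\theta,\gamma_{\mathfrak m})$ identifies $\pi^*T\mathcal M$ with $\mathcal H\oplus\mathfrak m$. Define a metric connection by
$$\nabla=D-J_{\lambda_i\gamma_{\mathfrak m}}\ \text{ on }\mathcal H_i,\qquad\nabla=d+\operatorname{ad}\gamma_{\mathfrak k}\ \text{ on }\mathfrak m.\tag{8}$$
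It is $K$-invariant, and $K$-invariant sections are parallel along the $K$-orbits. So it descends to $\mathcal M$.

Its torsion is $d^\nabla(\theta,\gamma_{\mathfrak m})$. For $U,U'\in\mathfrak m$ and $X,Y\in\mathcal H_i$, equation (7) and $d^D\theta=0$ give
$$T(U,U')=-[U,U']_{\mathfrak m},\qquad T(U,X)=-J_{\lambda_iU}X,\qquad T(X,Y)=-(\rho_i\mu_i(X,Y))_{\mathfrak m},$$
and $T(\mathcal H_i,\mathcal H_j)=0$ for $i\neq j$. Since $\rho_i$ is adjoint to $\lambda_i$, this is the 3-form (4). Moreover $\nabla J_c=J_{[\lambda_i\gamma_{\mathfrak k},c]}$. Along a curve with $\gamma_{\mathfrak k}=0$, all $J_c$ and all constant sections of $\mathfrak m$ are therefore parallel. Hence $\nabla T=0$.

For a regular collection, $\Sigma\times F$ is simply connected and $S$ is connected, so $\mathcal M$ is simply connected. A path in $\mathcal M$ lifts to a path tangent to $\mathcal H\oplus TF$, of the same length for the complete product metric on $\Sigma\times F$. So $\mathcal M$ is complete. ∎

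We also record the curvature. The connection $D-J_{\lambda_i\gamma}$ on $\mathcal H_i$ preserves every $J_c$. By (7) and (D1), its curvature is
$$R_i'=R^{N_i}+\nu_iJ_{\mu_i}.\tag{9}$$
So the values of $R'_i$ commute with every $J_c$. Put
$$C=d\gamma_{\mathfrak k}+[\gamma_{\mathfrak k},\gamma_{\mathfrak k}]=-\Big([\gamma_{\mathfrak m},\gamma_{\mathfrak m}]+\sum\rho_i\mu_i\Big)_{\mathfrak k}.$$
With $\mathfrak k$ acting on $\mathfrak m\oplus\mathcal H$ as in Theorem C, (8) gives
$$R=C+\sum R_i',\qquad Q(C(Z,Z'),A)=-\langle AZ,Z'\rangle\quad(A\in\mathfrak k).\tag{10}$$
The tensor $C$ is parallel. By (D3), its values span $\mathfrak k$.

## 3. The datum of a geometry

Let $M$ be a simply connected geometry, not necessarily complete. Fix $x\in M$ and put $V=T_xM$. Let $H$ be the holonomy group of $\nabla$, which is connected, and $\mathfrak h$ its Lie algebra. We identify parallel tensors with $H$-invariant tensors on $V$.

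### 3.1. The variable part of the curvature

Transport $R$ to $x$ along all paths, and let $\mathcal D$ be the span of the differences of the resulting tensors. The right side of (1) is parallel. So $\mathcal D$ is an $H$-invariant space of *algebraic* curvature tensors with values in $\mathfrak h$. Their values span an ideal $\mathfrak b=\mathfrak b(M)$ of $\mathfrak h$.

**Lemma 1.** *There is an orthogonal decomposition $V=V_0\oplus V_1\oplus\dots\oplus V_r$ with $\mathfrak b=\bigoplus_{i\geq1}\mathfrak b_i$, where $0\ne\mathfrak b_i\subset\mathfrak{so}(V_i)$ is irreducible. It is unique up to order and $H$-invariant. Elements of $\mathcal D$ vanish when an argument lies in $V_0$.*

*Proof.* Let $V_0$ be the fixed space of $\mathfrak b$, and decompose its complement orthogonally into irreducible modules. Let $B\in\mathcal D$. By pair symmetry, $B(X,Y)=0$ if $X\in V_0$ or if $X,Y$ lie in different summands. The Bianchi identity then gives $B(X,Y)Z=0$ for $X,Y\in V_i$ and $Z\perp V_i$. Hence $\mathfrak b=\bigoplus\mathfrak b_i$. The $V_i$ are pairwise inequivalent, so they are unique and the connected group $H$ preserves each of them. ∎

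Let $i\geq1$. The algebra $\mathfrak b_i$ preserves $T$ and fixes no nonzero vector of $V_i$. Therefore $T(X,Y,Z)=0$ for $X\in V_i$ and $Y,Z\perp V_i$. It follows that
$$T\in\Lambda^3V_0\oplus\bigoplus_i\big(\Lambda^3V_i\oplus (V_0\otimes\mathfrak z_i)\big),$$
where $\mathfrak z_i$ is the centralizer of $\mathfrak b_i$ in $\mathfrak{so}(V_i)$. By Schur's lemma, $\mathfrak z_i$ is $0$, $\operatorname{Im}\mathbb C$ or $\operatorname{Im}\mathbb H$. Put
$$\mathfrak m=V_0,\qquad \tau_i=T|_{V_i},\qquad\lambda_i(U)=-T_U|_{V_i}\in\mathfrak z_i\quad(U\in\mathfrak m).$$

**Lemma 2.** *If $\lambda_i\neq0$, then $\tau_i=0$.*

*Proof.* Pair (1), for $X,Y,Z\in V_i$, with $U\in\mathfrak m$. The left side vanishes, so $\mathfrak S\,\tau_i(X,Y,T_UZ)=0$. Thus $\lambda_i(U)$ annihilates $\tau_i$. A nonzero element of $\mathfrak z_i$ is a multiple of a complex structure $J$. Then $e^{\pi J}=-1$ preserves the 3-form $\tau_i$, which must vanish. ∎

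If $\lambda_i=0$, then $V_i$ splits off. The factor has irreducible holonomy and $\nabla R\ne0$. By the theorem of [CS, MS1] quoted in §1, it is one of the $M_j$ in Theorem A.

The algebra $\mathfrak b$ is additive under products. We may therefore remove these factors, and **assume from now on that every $\lambda_i$ is nonzero**. Let $\mathfrak c_i\subset\mathfrak z_i$ be the Lie algebra generated by $\lambda_i(\mathfrak m)$. It is $H$-invariant, and we identify it with $\operatorname{Im}\mathbb C$ or $\operatorname{Im}\mathbb H$. Define $\mu_i$ on $V_i$ as for blocks, and extend it by zero.

### 3.2. The parallel part of the curvature

Let $\mathcal V$ and $\mathcal H_i$ be the parallel subbundles given by $\mathfrak m$ and $V_i$, and put $\mathcal H=\bigoplus\mathcal H_i$. On $\mathcal H_i$ define
$$D_Z=\nabla_Z+\lambda_i(Z_{\mathfrak m}).$$
By Lemma 2, the $\mathcal H_i$-component of $T(Z,Z')$ is $-\lambda_i(Z_{\mathfrak m})Z'_i+\lambda_i(Z'_{\mathfrak m})Z_i$. Hence $d^D\theta=0$ for the projection $\theta$ onto $\mathcal H$. So $\mathcal V$ is a Riemannian foliation with transverse connection $D$, and its local leaf spaces are Riemannian products $\prod N_i$. Since $\lambda_i$ is $\nabla$-parallel,
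$$R^{N_i}(Z,Z')=R(Z,Z')|_{\mathcal H_i}+\lambda_i(T(Z,Z')_{\mathfrak m})+[\lambda_iZ_{\mathfrak m},\lambda_iZ'_{\mathfrak m}].\tag{11}$$
Together with the last statement of Lemma 1, this shows that $R-\sum R^{N_i}$ is $\nabla$-parallel.

**Lemma 3.** *There are constants $\nu_i$ such that the values of $R_i'=R^{N_i}+\nu_iJ_{\mu_i}$ commute with $\mathfrak c_i$.*

*Proof.* The connection $D$ preserves the bundle $\mathfrak c_i$. In the complex case any constant works, and we choose $\nu_i$ by the rule (3), applied on $M$.

In the quaternionic case, $R^{N_i}$ takes values in the normalizer $\mathfrak c_i\oplus\mathfrak{sp}(V_i)$. Let $B$ be its $\mathfrak c_i$-component. Since $\mathfrak b_i\subset\mathfrak{sp}(V_i)$, the tensor $B$ is $\nabla$-parallel. In particular it is $\mathfrak b_i$-invariant, so $B\in\mathfrak c_i\otimes\mathfrak c_i$.

For $U\in\mathcal V$ we also have $D_UB=0$, because $R^{N_i}$ is pulled back from $N_i$. Thus $B$ is annihilated by $\lambda_i(\mathfrak m)$, hence by $\mathfrak c_i$. The invariant elements of $\mathfrak c_i\otimes\mathfrak c_i$ are the multiples of $J_{\mu_i}$. So $B=-\nu_iJ_{\mu_i}$, and $\nu_i$ is constant because $B$ is parallel. ∎

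Put $C=R-\sum R_i'$. This tensor is parallel and pair symmetric, and (11) becomes
$$C(Z,Z')|_{V_i}=-\lambda_i(T(Z,Z')_{\mathfrak m})-[\lambda_iZ_{\mathfrak m},\lambda_iZ'_{\mathfrak m}]-\nu_i\mu_i(Z,Z').\tag{12}$$
Hence $C\in\operatorname{Sym}^2\mathfrak q$, where $\mathfrak q=\mathfrak{so}(\mathfrak m)\oplus\bigoplus\mathfrak c_i$. Let $\mathfrak k\subset\mathfrak q$ be the image of $C:\Lambda^2V\to\mathfrak{so}(V)$.

The values of $R$ annihilate the parallel tensors $T$ and $C$. The values of $R_i'$ do so too, since they act trivially on $\mathfrak m$ and centralize $\mathfrak q$. Therefore $\mathfrak k$ annihilates $T$ and $C$. In particular $\mathfrak k$ is a Lie algebra.

### 3.3. The Lie algebra

On $\mathfrak g=\mathfrak k\oplus\mathfrak m$, extend the bracket of $\mathfrak k$ by
$$[A,U]=AU,\qquad[U,U']=-C(U,U')-T(U,U').$$
Let $Q$ be the given metric on $\mathfrak m$, declare $\mathfrak k\perp\mathfrak m$, and define $Q$ on $\mathfrak k$ by
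$$Q(C(Z,Z'),A)=-\langle AZ,Z'\rangle.$$
Since $C$ is symmetric and $\mathfrak k$-invariant with image $\mathfrak k$, this is well defined, symmetric, nondegenerate and $\mathfrak k$-invariant. Extend $\lambda_i$ to $\mathfrak g$ by $\lambda_i(A)=A|_{V_i}$.

**Proposition 4.** *$(\mathfrak g,Q,\mathfrak k,\lambda_i)$ is a datum of type $(\mathfrak c_i,\nu_i)$.*

*Proof.* The Jacobi identity with an argument in $\mathfrak k$ follows from the invariance of $T$ and $C$. For three arguments in $\mathfrak m$, its $\mathfrak m$-component is (1). Its $\mathfrak k$-component vanishes because
$$\mathfrak S\,Q\big(C(T(U,U'),U''),A\big)=\mathfrak S\,T(U,U',AU'')=0.$$
The form $Q([\cdot,\cdot],\cdot)$ is alternating by construction, so $Q$ is invariant.

The map $\lambda_i$ is a homomorphism on $\mathfrak k$. Invariance of $T$ gives $\lambda_i[A,U]=[\lambda_iA,\lambda_iU]$, and (12) gives $\lambda_i[U,U']=[\lambda_iU,\lambda_iU']$.

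For $X,Y\in V_j$, pairing with $\mathfrak k$ and with $\mathfrak m$ shows that
$$\rho_j\mu_j(X,Y)=-C(X,Y)-T(X,Y).\tag{13}$$
Applying $\lambda_i$ and using (12) gives $\lambda_i\rho_j\mu_j(X,Y)=\nu_i\mu_i(X,Y)$. Since $\mu_j$ is onto $\mathfrak c_j$, this is (D1). Conditions (D2) and (D3) hold by construction. ∎

## 4. Integration

Assume now that $M$ is also complete. We show that it is the model of a regular collection with the datum just found.

### 4.1. An action of $G$

Let $\mathfrak z$ be the kernel of $\mathfrak k\to\mathfrak{so}(\mathfrak m)$. It is an ideal of $\mathfrak g$, and we use bars for quotients by $\mathfrak z$. Since $\lambda_i(\mathfrak z)$ commutes with $\lambda_i(\mathfrak m)$, the representation $\operatorname{ad}\circ\lambda_i$ factors through $\bar{\mathfrak g}$.

The kernel of $\bar\rho_i$ is an ideal of $\mathfrak c_i$, and it is proper because $\lambda_i(\mathfrak m)\neq0$. Hence $\bar\rho_i$ is injective. Denote its image by $\mathfrak n_i$.

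Let $\pi:P\to M$ be the holonomy bundle of $(\mathcal V,\nabla)$, consisting of frames $\mathfrak m\to\mathcal V_y$. By the Ambrose–Singer theorem, its connected structure group has Lie algebra $\bar{\mathfrak k}$. An element of $H$ that is trivial on $\mathfrak m$ fixes $\lambda_i(\mathfrak m)$, hence $\mathfrak c_i$, pointwise. So parallel transport defines endomorphisms $J_c$ of $\pi^*\mathcal H_i$ for $c\in\mathfrak c_i$, and $\mathfrak c_i$-valued forms $\mu_i$ on $P$.

Following [CMS], let $\gamma=\gamma_{\mathfrak k}+\gamma_{\mathfrak m}$ be the $\bar{\mathfrak g}$-valued sum of the connection form and the soldering form of $\mathcal V$. The structure equations say that the curvature of $\gamma_{\mathfrak k}$ is $\bar C$, and that the covariant exterior derivative of $\gamma_{\mathfrak m}$ is $T(\cdot,\cdot)_{\mathfrak m}$. Also $\nabla J_c=J_{[\lambda_i\gamma_{\mathfrak k},c]}$. By (13) and the definitions of the bracket and of $D$, these equations are exactly (7), with $\bar\rho_i$ in place of $\rho_i$.

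For $Z\in\bar{\mathfrak g}$, let $Z^\sharp$ be the vector field on $P$ with $\gamma(Z^\sharp)=Z$ and $\pi_*Z^\sharp\in\mathcal V$. By (7),
$$[Z^\sharp,Z'^\sharp]=[Z,Z']^\sharp,\qquad \mathcal L_{Z^\sharp}\gamma=-[Z,\gamma].$$
So these fields preserve $\ker\gamma\cong\pi^*\mathcal H$. Since $d^D\theta=0$, we have $\mathcal L_{Z^\sharp}=D_{Z^\sharp}$ on this bundle. Their flows therefore preserve each $\mathcal H_i$ and its metric.

The connection metric $\pi^*g+|\gamma_{\mathfrak k}|^2$, formed with the norm of $\mathfrak{so}(\mathfrak m)$, is complete. The $Z^\sharp$ have constant length, so they are complete. By Palais' theorem [Pa] they integrate to a right action of $G$ on $P$.

For $p\in P$, the map $a\mapsto\pi(pa)$ from $G$ to $M$ has constant rank. Its differential has the left-invariant distribution $\mathfrak k$ as kernel. So $K$ is a component of a fibre, and $K$ is closed.

### 4.2. The blocks

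Let $\mathcal O\to P$ be the bundle of $r$-tuples of oriented orthonormal frames of the $\mathcal H_i$. It has a coframe $(\theta_i,\phi_i,\gamma)$, where $\theta_i$ is the $V_i$-valued soldering form and $\phi_i$ is the connection form of $D$. Besides (7), we have
$$d\theta_i+\phi_i\wedge\theta_i=0,\qquad d\phi_i+[\phi_i,\phi_i]=R^{N_i}.\tag{14}$$
Both $R^{N_i}$ and $\mu_i$ vanish if one argument lies in $\ker\theta_i$.

Let $\mathcal X_i$ be the space of vector fields on which the coframe takes a constant value in $V_i\oplus\mathfrak{so}(V_i)\oplus\mathfrak n_i$. The $\mathfrak n_i$ are mutually commuting ideals. Hence (7) and (14) show that
$$[\mathcal X_i,\mathcal X_j]=0\quad(i\ne j),$$
and that each $\mathcal X_i$ spans an involutive distribution. These fields are complete, because they have constant length for the complete connection metric on $\mathcal O\to M$.

Let $\mathcal G_i$ be the group generated by the flows of $\mathcal X_i$. Fix $o\in\mathcal O$ over the identity frame at $x$, and let $\mathcal O_i=\mathcal G_io$ be the leaf through $o$. The groups $\mathcal G_i$ commute with each other, so
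$$\prod\mathcal O_i\to\mathcal O,\qquad(f_1o,\dots,f_ro)\mapsto f_1\cdots f_r\,o\qquad(f_i\in\mathcal G_i)\tag{15}$$
is well defined. It is smooth, because compositions of flows give coordinates on the leaves. It maps each field of $\mathcal X_i$ on the $i$-th factor to the same field on $\mathcal O$.

The compact group $SO(V_i)$ acts freely on $\mathcal O_i$. Let $\Sigma_i$ be the universal cover of $\mathcal O_i/SO(V_i)$. It is immersed in $P$ as an integral manifold of $\mathcal H_i\oplus\mathfrak n_i^\sharp$. On it put $\xi_i(c)=(\bar\rho_ic)^\sharp$, so that $\gamma=\bar\rho_i\eta_i$. By (D1) and the injectivity of $\bar\rho_i$, the equations (7) restrict to (2). Thus $\Sigma_i$ is a block.

Leaves of a foliation of a complete manifold are complete, so $\Sigma_i$ is complete. In particular it is the universal cover of a leaf of $\mathcal H_i\oplus\mathfrak n_i^\sharp$ in $P$.

The map (15) induces $\Phi:\Sigma=\prod\Sigma_i\to P$. It maps each $\mathcal H_i$ isometrically onto $\mathcal H_i\subset\ker\gamma$, and
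$$\Phi(\sigma s)=\Phi(\sigma)\rho(s),\qquad\Phi^*\gamma=\sum\bar\rho_i\eta_i.$$
Differentiating the last equation on $\mathcal H_i$ gives $\Phi^*\mu_i=\mu_i$.

### 4.3. The quotient

Define
$$\Psi:\Sigma\times G/K\to M,\qquad\Psi(\sigma,aK)=\pi(\Phi(\sigma)a).$$
This map is $S$-invariant, and its differential maps $\mathcal H\oplus TF$ isometrically onto $TM$. The element $a\in G$ transforms $\gamma$, and hence $\sum\bar\rho_i\mu_i$, by $\operatorname{Ad}_{a^{-1}}$. By (13), the form $T$ therefore corresponds to (4).

So $\Psi$ is a submersion, and the components of its fibres are the $S$-orbits. Call $\mathcal H\oplus TF$ horizontal. Horizontal lifting preserves length and $\Sigma\times F$ is complete, so every path lifts. By Ehresmann's theorem $\Psi$ is a fibre bundle. Since $M$ is simply connected, the fibres are connected, and each is a single orbit.

Horizontal lifting commutes with $S$, so stabilizers are constant along horizontal paths. By (2), the horizontal distribution is bracket generating. By Chow's theorem any two points are joined by a horizontal path, so all stabilizers equal the kernel $\Gamma$ of the action. Thus $\Psi$ is a principal $S/\Gamma$-bundle. The collection is regular, and $M$ is its model.

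This proves Theorem A(2), except that the blocks are essential, which is shown in §5.

### 4.4. The local statement

Choose a simply connected neighbourhood of $x$ for which $\dim\mathfrak b$ is minimal. Then $\mathfrak b$ does not change when the neighbourhood shrinks. Section 3 applies, and the summands with $\lambda_i=0$ split off locally as irreducible factors with $\nabla R\ne0$.

In §§4.1–4.3 use local flows, small pieces of leaves and a neighbourhood of the identity in $G$. We obtain a submersion $\Psi$ onto a neighbourhood of $x$. Its fibres are the local $S$-orbits, and it identifies the metric and the torsion with those of the local model. This proves Theorem A(4). ∎

## 5. Uniqueness, holonomy and spinors

For a simply connected block, define $\mathfrak b(\Sigma)$ as in §3.1, using $R^N$ and $D$-parallel transport. It is an ideal of the holonomy algebra of $D$, and the proof of Lemma 1 applies to it. Consequently $\mathfrak b(\Sigma)$ is irreducible on $\mathcal H$ if and only if $D$ has irreducible holonomy and $DR^N\neq0$.

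**Lemma 5.** *For the model of a regular collection, $\mathfrak b(\mathcal M)=\bigoplus\mathfrak b(\Sigma_i)$.*

*Proof.* By (8), the parallel transports of $\nabla$ and $D$ on $\mathcal H_i$ differ by an element of $\exp J_{\mathfrak c_i}$. This group fixes $R_i'$, since $R'_i$ is pair symmetric and its values commute with $J_{\mathfrak c_i}$. So both connections transport $R_i'$ in the same way. The tensor $C$ in (10) is $\nabla$-parallel, and $R_i'-R^{N_i}$ is $D$-parallel. Paths in $\mathcal M$ lift to $\Sigma\times F$, and paths in each $\Sigma_i$ project to $\mathcal M$. The claim follows. ∎

For the blocks of §4.2, Lemma 5 shows that $\mathfrak b(\Sigma_i)=\mathfrak b_i$ is irreducible. The rule (3) gives the same constant on $M$ and on $\Sigma_i$, since $\Psi$ is onto. So the blocks are essential, and Theorem A(2) is proved.

**Proof of Theorem A(3).** Apply §3 to a product as in A(2). By Lemma 5, the summands $V_i$ with $i\geq1$ are the tangent spaces of the $M_j$ and the spaces $\mathcal H_i$. The former are characterized by $\lambda_i=0$. So the geometry determines the $M_j$ and $\mathcal M$.

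It remains to show that §§3–4, applied to $\mathcal M$ at any point $[\sigma,aK]$, return the given collection. The torsion recovers $\mathfrak c_i$ and $\lambda_i|_{\mathfrak m}$. The constants $\nu_i$ are recovered by (3) or (9). Then (10) recovers $C$, $\mathfrak k$, $Q$ and the bracket. So the datum is recovered.

The map $\Sigma_i\to\Sigma\times G\to P$, with the other coordinates fixed, is a complete simply connected integral manifold of $\mathcal H_i\oplus\mathfrak n_i^\sharp$. So §4.2 returns $\Sigma_i$, with $\eta_i$ replaced by $a^{-1}\cdot\eta_i$.

This twist does not change the isomorphism class. The ideal $\mathfrak a_0=\sum_{\nu_i=0}\rho_i(\mathfrak c_i)$ is isotropic, so it meets $\mathfrak m$ trivially. Taking orthogonal complements gives $\mathfrak k+\bigcap_{\nu_i=0}\ker\lambda_i=\mathfrak g$. We can therefore choose $a$ within its coset $aK$ so that it acts trivially on every $\mathfrak c_i$ with $\nu_i=0$. For $\nu_i\ne0$, the twist is undone by the action of $S$ on $\Sigma_i$. ∎

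**Proof of Theorem C.** Berger's theorem [Bes, Ch. 10] applies to $D$, since its proof uses only the Bianchi identities and the Ambrose–Singer theorem. The algebra $\mathfrak b(\Sigma_i)$ is an irreducible ideal of the holonomy algebra of $D$.

In the complex case that holonomy algebra is $\mathfrak u(n)$, $\mathfrak{su}(n)$ or $\mathfrak{sp}(n/2)$. We have $\mathfrak b(\Sigma_i)\subset\mathfrak{su}(n)$ exactly when the Ricci form is parallel, that is, when $N_i$ is Einstein.

In the quaternionic case $\mathfrak b(\Sigma_i)\subset\mathfrak{sp}(n)$ by (9). Equality follows from Berger's list for $n\geq2$, and from irreducibility for $n=1$.

So $\mathfrak b(\Sigma_i)$ is the algebra $\mathfrak b_i$ of the table. In each case $R_i'$ takes values in $\mathfrak b_i$; in the Kähler–Einstein case this is the normalization (3). The holonomy algebra of $\nabla$ contains $\bigoplus\mathfrak b_i$ by Lemma 5. By (10) and Ambrose–Singer, it equals $\mathfrak k+\bigoplus\mathfrak b_i$.

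Parallel spinors are the invariants of this algebra in $\Delta_{\mathfrak m}\otimes\bigotimes\Delta_{V_i}$. The $\mathfrak b_i$-invariants of $\Delta_{V_i}$ are classical (see [W]):

* For $\mathfrak{su}(n)$ they are the two extreme summands of $\Lambda^{0,*}$, on which $J$ acts by $\pm in/2$.
* For $\mathfrak u(n)$ there are none.
* For $\mathfrak{sp}(n)$ they form the $\mathfrak{sp}(1)$-module $\operatorname{Sym}^n\mathbb C^2$.

These are the modules $W_i$. ∎

## 6. Proof of Theorem B

Each listed example satisfies (D1), because $\rho_i$ takes values in $\mathfrak l^*$ when $\nu_i=0$.

Conversely, take a datum. If $\nu_i\neq0$, then $\rho_i(\mathfrak c_i)$ is a nondegenerate ideal, which $\lambda_i$ identifies with $(\mathfrak c_i,\nu_i^{-1}\langle\cdot,\cdot\rangle)$. These ideals are orthogonal to each other and to the isotropic ideal $\mathfrak a_0=\sum_{\nu_i=0}\rho_i(\mathfrak c_i)$.

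Enlarge their sum to a maximal nondegenerate reductive ideal $\mathfrak r'$ orthogonal to $\mathfrak a_0$. Then $\mathfrak r'=\bigoplus_{\nu_i\neq0}\mathfrak c_i\oplus\mathfrak r$. We show that $\mathfrak d=\mathfrak r'^\perp$ is a double extension. From now on, orthogonal complements are taken in $\mathfrak d$.

By (D3), $\mathfrak k$ is compact and preserves a positive definite inner product on $\mathfrak g$. The same holds for its projection $\mathfrak k'$ to $\mathfrak d$, acting on $\mathfrak d$. If $\mathfrak j\subset\mathfrak d$ is an ideal on which $Q\le0$, then $\mathfrak j\cap\mathfrak m=0$, and therefore
$$\mathfrak k'+\mathfrak j^\perp=\mathfrak d.\tag{16}$$

Let $\mathfrak a\supset\mathfrak a_0$ be a maximal isotropic ideal of $\mathfrak d$. Invariance of $Q$ gives $[\mathfrak a,\mathfrak a^\perp]=0$. Choose an ideal $\mathfrak l$ of $\mathfrak k'$ complementary to $\mathfrak k'\cap\mathfrak a^\perp$. By (16), $\mathfrak d=\mathfrak l\ltimes\mathfrak a^\perp$, and $Q$ identifies $\mathfrak a$ with $\mathfrak l^*$. The space $E=(\mathfrak l\oplus\mathfrak a)^\perp$ is nondegenerate and $\mathfrak l$-invariant, and $\mathfrak a^\perp=E\oplus\mathfrak a$.

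By maximality of $\mathfrak a$, every minimal $\mathfrak d$-submodule of $\mathfrak a^\perp/\mathfrak a$ is nondegenerate. So $\mathfrak a^\perp/\mathfrak a$ is an orthogonal sum of minimal ideals of $\mathfrak d/\mathfrak a$, each simple or abelian. The preimage of a simple one would be a central extension. Its derived algebra would be a nondegenerate simple ideal of $\mathfrak d$ orthogonal to $\mathfrak a$, contradicting the maximality of $\mathfrak r'$. Hence $[E,E]\subset\mathfrak a$, and this bracket is determined by $Q([e,e'],l)=Q([l,e],e')$.

It remains to see that $E$ is positive definite. Since $\mathfrak l$ preserves a definite inner product, there is an $\mathfrak l$-invariant orthogonal splitting $E=E_+\oplus E_-$ into positive and negative parts. Apply (16) to $\mathfrak j=E_-\oplus\mathfrak a$. The algebra $\mathfrak d/\mathfrak j^\perp=\mathfrak l\ltimes E_-$ is a quotient of $\mathfrak k'$, hence compact, so $[\mathfrak l,E_-]=0$. Then $E_-$ is central in $\mathfrak d$, nondegenerate and orthogonal to $\mathfrak a$. Maximality of $\mathfrak r'$ gives $E_-=0$.

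Finally, if $\nu_i=0$ then $\rho_i(\mathfrak c_i)\subset\mathfrak a$. So $\lambda_i$ vanishes on $\mathfrak r'\oplus\mathfrak a^\perp$ and factors through $\mathfrak l$. ∎

## 7. Proof of Theorem D

### The family (5)

Write $J_i$ for the complex structure on $\mathcal H_i$. Use $\gamma$ to identify the span of the two Reeb fields with the Euclidean plane. Take the trivial connection on this plane bundle, and the connection $D-\langle v_i,\gamma\rangle J_i$ on $\mathcal H_i$. As in §2, this connection has torsion $T$ and $\nabla T=0$. Its curvature is
$$R=R^{N_1}+R^{N_2}+\sum_{i,j}\langle v_i,v_j\rangle\,\omega_j\otimes J_i.$$

Suppose $N_1^4$ and $N_2^2$ have Einstein constants $2\nu_1$ and $\nu_2$. Then $R$ is the sum of an $\mathfrak{su}(2)$-valued tensor on $\mathcal H_1$ and
$$\sum_{i,j}(\langle v_i,v_j\rangle-\nu_i\delta_{ij})\,\omega_j\otimes J_i.$$
On $\mathfrak{su}(2)$-invariant spinors, $(J_1,J_2)$ has the eigenvalues $\frac{\sqrt{-1}}2(\pm2,\pm1)$. So a nonzero $\mathfrak{su}(2)$-invariant spinor is killed by the holonomy algebra exactly when the matrix $(\langle v_i,v_j\rangle-\nu_i\delta_{ij})$ annihilates $(2,1)$ or $(2,-1)$. Changing the signs of $\eta_2$, $J_2$ and $v_2$ exchanges the two cases, and the first is (6). In dimension 8, fixing a nonzero spinor is equivalent to lying in a copy of $\mathfrak{spin}(7)$ defined by a Spin(7)-structure. This proves the converse statement.

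### Classification

Suppose $M$ is neither a product of geometries nor naturally reductive. No factor $M_j$ with $T\ne0$ has dimension 8, so $M$ is a model with $r\geq1$. It has a parallel spinor. By Theorem C, each $V_i$ has dimension at least 4, and complex blocks are transversely Einstein. Since $\mathfrak m\neq0$, we have $r=1$, and $(\dim V_1,\dim\mathfrak m)$ is $(6,2)$ or $(4,4)$.

If $\dim\mathfrak m=4$, then $T|_{\mathfrak m}=u\lrcorner\operatorname{vol}$ for a $\mathfrak k$-fixed vector $u$.

*A quaternionic block.* Here $\dim\mathfrak m=4$, and $\mathfrak m'=\mathfrak m\cap\ker\lambda_1$ is $\mathfrak k$-invariant of dimension 1 or 2. If $\mathfrak k$ acts trivially on $\mathfrak m'$, invariance of $Q$ gives $[\mathfrak m',\mathfrak m]\subset\mathfrak m\cap\ker\lambda_1=\mathfrak m'$. Then $\mathfrak m'$ splits off.

Otherwise $\mathfrak m'$ and its complement $\mathfrak m''$ are planes, and $\mathfrak k$ rotates $\mathfrak m'$. It also rotates $\mathfrak m''$. If it did not, $\lambda_1(\mathfrak k)$ would commute with $\lambda_1(\mathfrak m)$ and hence vanish, and $\lambda_1(\mathfrak g)$ would be a 2-dimensional subalgebra of $\operatorname{Im}\mathbb H$, which is impossible. So $u=0$, and again $\mathfrak m'$ splits off. The quaternionic case therefore does not occur.

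*A complex block.* Write $\lambda_1(U)=\langle U,v_1\rangle J_1$, where $0\ne v_1\in\mathfrak m$ is $\mathfrak k$-fixed. If $\dim\mathfrak m=2$, or if $\dim\mathfrak m=4$ and $u\in\mathbb Rv_1$, then $\mathfrak m\cap v_1^\perp$ splits off. So $\dim\mathfrak m=4$, and $u,v_1$ span a plane $\Pi$. Then
$$T=-v_1\wedge\omega_1-v_2\wedge\omega_2,$$
where $\omega_2$ is the area form of $\mathfrak m\cap\Pi^\perp$, and $v_2\in\Pi$ is nonzero and orthogonal to $u$. If $v_1\in\mathbb Rv_2$, then $u$ splits off. So $v_1,v_2$ is a basis of $\Pi$.

The vectors of $\Pi$ define invariant parallel fields on $F$. There $u$ splits off, so $F=\Sigma_2\times\mathbb R$. The factor $\Sigma_2$ is a complex block with Reeb field $v_2$, because $dv_2^\flat=v_2\lrcorner T|_{\mathfrak m}=-|v_2|^2\omega_2$. Its transverse curvature is constant by homogeneity.

The element $\rho_1(i)$ is central in $\mathfrak g$, with $\mathfrak m$-component $v_1$. So $S=\mathbb R$ acts on $F$ along the field $v_1$, which has a nonzero constant component along the factor $\mathbb R$. Each orbit in $\Sigma_1\times F$ therefore meets $\Sigma_1\times\Sigma_2\times\{0\}$ exactly once. Modulo the orbits, the Reeb field of $\Sigma_1$ equals $v_1$. So $M$ is the geometry (5). Its holonomy algebra contains $\mathfrak b_1=\mathfrak{su}(2)$, and (6) follows from the computation above.

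### Irreducible inhomogeneous examples

Choose a basis with $\langle v_1,v_2\rangle>0$, so that both constants in (6) are positive. Let $\Sigma_2=S^3$, and let $\Sigma_1$ be the canonical circle bundle over a Kähler–Einstein cubic surface [T]. Scale $h_i$ and $\eta_i$ so that (2) and (6) hold.

Then $M$ is compact and simply connected, with $b_2=6$. For a compact simply connected homogeneous space, $b_2$ is at most the rank of the isotropy group, hence at most half the dimension. So $M$ is not homogeneous.

On a compact manifold, the covariant derivative of a Killing field lies in the Riemannian holonomy algebra [K1]. The Reeb fields are $\nabla$-parallel, hence Killing, and their Levi-Civita derivatives span $\mathbb RJ_1\oplus\mathbb RJ_2$. So the Riemannian holonomy algebra contains $J_i$. It then also contains
$$\nabla^g_XJ_i=-\tfrac12[T_X,J_i]=\pm\tfrac12\,v_i\wedge X\qquad(X\in\mathcal H_i).$$
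Hence it contains $\mathfrak{so}(\mathcal H_i\oplus\mathbb Rv_i)$ for $i=1,2$. These two subspaces span $TM$ and are not orthogonal, so $g$ is irreducible. ∎
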